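# Stochastic nonlinear Schrödinger equation with space-time white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Wick ordered cubic nonlinear Schrödinger equation on the circle forced by additive space-time white noise, the critical case left open by Forlano, Oh, and Wang. For zero initial data, and for random data whose law is absolutely continuous with respect to a white noise, we prove that the frequency truncations converge in law, globally in time and along the full sequence. The limit does not depend on the truncation. It is a Markov process, it solves the equation, and it carries white noise of variance $\alpha$ to white noise of variance $\alpha+t$.

## 1. Introduction

### 1.1. Stochastic nonlinear Schrödinger equation

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ carry the normalized measure. Our subject is the Wick ordered stochastic cubic nonlinear Schrödinger equation (SNLS)

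$$
i\partial_tu-\partial_x^2u+\mathcal N(u)=\phi\xi,\qquad u|_{t=0}=u_0,\qquad \mathcal N(u)=\Big(|u|^2-2\int_{\mathbb T}|u|^2dx\Big)u. \tag{1.1}
$$

Here $\xi=\partial_tW$ is a space-time white noise: $W=\sum_n\beta_ne^{inx}$, with independent complex Brownian motions normalized by $\mathbb E|\beta_n(t)|^2=t$. We write $S(t)=e^{-it\partial_x^2}$ and $\|f\|_{\mathcal FL^{\sigma,p}}=\|\langle n\rangle^\sigma\widehat f(n)\|_{\ell^p}$. For $\alpha\ge0$, let $\mu_\alpha$ be white noise of variance $\alpha$, under which the Fourier coefficients are independent centered complex Gaussians of variance $\alpha$. In particular $\mu_0=\delta_0$.

When $\phi$ is Hilbert–Schmidt on $L^2$, the unrenormalized equation was solved by Cheung and Mosincat [2]. Forlano, Oh, and Wang [6] proved pathwise local well-posedness of (1.1) in $\mathcal FL^{\sigma,p}$, for $\sigma>0$ and $1<p<\infty$, when $\phi$ is $\gamma$-radonifying with values in that space. This covers $\phi=\langle\partial_x\rangle^{-\varepsilon}$ for every $\varepsilon>0$. They identified $\phi=\mathrm{Id}$ as critical and left it open, even locally in time. Oh, Quastel, and Sosoe [12] constructed global dynamics for the stochastic KdV equation with white noise data and forcing. They conjectured that $\{\mu_{1+t}\}_{t\geq 0}$ is also an evolution system of measures for SNLS with $\phi=\mathrm{Id}$.

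Without forcing, (1.1) is well-posed in $L^2$ by Bourgain [1], and in $\mathcal FL^{0,p}$, $p<\infty$, by Grünrock–Herr [7] and Oh–Wang [14]. Gaussian data below $L^2$ were treated by Colliander and Oh [3]. White noise data are critical for the probabilistic scaling of Deng, Nahmod, and Yue [5], and were handled for fourth order dispersion by Oh, Tzvetkov, and Wang [13].

The closest result to ours is a recent preprint of Deya [4]. It shows that the Galerkin approximations of the unforced defocusing equation with white noise data converge in probability. The proof builds Birkhoff-type coordinates in which the flow is a rotation, a structure that forcing destroys. To our knowledge, no solution of (1.1) with $\phi=\mathrm{Id}$ had been constructed.

A *cutoff at scale $N$* is an even function $m:\mathbb Z\to[0,1]$, non-increasing in $|n|$, with $m(n)=1$ for $|n|\le N$ and $m(n)=0$ for $|n|>2N$. The Dirichlet projection is an example. Let $\Pi_m$ be the corresponding Fourier multiplier, put $\mathcal N_m(u)=\Pi_m\mathcal N(\Pi_mu)$, and let $u^m$ solve

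$$
i\partial_tu^m-\partial_x^2u^m+\mathcal N_m(u^m)=\xi,\qquad u^m|_{t=0}=u_0. \tag{1.2}
$$

**Theorem 1.1.** *Let $\alpha\ge0$, $1\le p<\infty$, and $\sigma p<-1$. Let $u_0$ be independent of $\xi$, with law $\nu\ll\mu_\alpha$.*

(i) *For any cutoffs $m_N$ at scale $N$, the pair $(u^{m_N},W)$ converges in law in $C(\mathbb R_+;\mathcal FL^{\sigma,p})^2$ as $N\to\infty$. The law of the limit $(u,W)$ does not depend on the cutoffs.*

(ii) *The limit is a global martingale solution of (1.1) with $\phi=\mathrm{Id}$. Namely, $u(0)$ has law $\nu$, the process $W$ is a cylindrical Wiener process for the filtration generated by $(u,W)$, and for every $t\geq 0$ and any cutoffs $m_K$ at scale $K$,*

$$
u(t)=S(t)u(0)+i\lim_{K\to\infty}\int_0^tS(t-t')\mathcal N_{m_K}(u(t'))\,dt'-i\int_0^tS(t-t')\,dW(t'),
$$

*where each Fourier coefficient converges in probability.*

(iii) *The process $u$ is Markov. If $\nu=\mu_\alpha$, then $u(t)$ has law $\mu_{\alpha+t}$ for all $t\geq0$.*

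Thus the smoothing of the noise required in [6] is removed, and the solutions are global. Part (iii) proves the conjecture of [12] for these martingale solutions. The theorem includes $u_0=0$. By the Cameron–Martin theorem, it also includes the sum of any $L^2$ function and a white noise of positive variance.

**Remark 1.2.** (i) Uniqueness is obtained in the sense that all truncations have the same limit in law. We do not prove pathwise uniqueness or uniqueness among all martingale solutions, and we do not treat general deterministic data. For smoothed noise, [6] gives a stronger notion of local solution.

(ii) Integrability is not used. The proof applies unchanged with $-\mathcal N$ in place of $\mathcal N$.

### 1.2. On the criticality and the role of the noise

The mode $n$ interacts with the modes $n+k$, $n+l$, $n+k+l$, and time oscillation gives this interaction the size $|kl|^{-1}$. For white noise, nothing improves as $|n|\to\infty$. Our estimates at scale $N$ hold on time intervals of length $N^{-\varepsilon}$, and iterating them pathwise would cost a factor $\exp(N^\varepsilon)$. We compare laws instead, so that errors add. There are three steps.

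1. Because of the noise, the density of the solution relative to $\mu_t$ satisfies an energy inequality. It is therefore concentrated on Wiener chaoses of moderate order.
2. We switch off all interactions between a window of frequencies and its complement. After a quadratic counterterm is added, the time integral of the removed Hamiltonian has size $N^\varepsilon$.
3. This is not small. However, its Poisson bracket with a chaos of moderate order is small for most positions of the window, by Galilean invariance and conservation of momentum.

Several tools come from earlier work. The family $\mu_t$ replaces an invariant measure, as in [12]. Energy estimates for Kolmogorov equations with rough drift are classical; see Le Bris–Lions [10]. Chaos expansions of the generator were used for the stochastic Burgers equation by Gubinelli–Perkowski [8], and for the Galerkin NLS in [4], where a constant frequency shift due to truncation also appears. Our bisection of iterated integrals follows Lyons' extension theorem [11].

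Section 2 collects Gaussian calculus, and Section 3 treats the truncated dynamics. The nonlinear estimates are in Section 4, and Theorem 1.1 is proved in Section 5. Appendix A evaluates a resonant sum.

## 2. Gaussian spaces and their properties

Fix $T\ge1$. All times lie in $[0,T]$, and scales are integers $\ge2$. Implicit constants may depend on $T$, $\varepsilon$, integrability exponents, and orders of expansion, but never on scales or cutoffs. For the facts on Wiener chaos used below, see [9].

We identify a distribution with its sequence of Fourier coefficients $x\in\mathbb C^{\mathbb Z}$. With the Wirtinger derivatives $\partial_n,\bar\partial_n$, set

$$
|\nabla F|^2=\sum_n\big(|\partial_nF|^2+|\bar\partial_nF|^2\big),\qquad \{F,G\}=i\sum_n\big(\partial_nF\,\bar\partial_nG-\bar\partial_nF\,\partial_nG\big).
$$

Then $|\{F,G\}|\le|\nabla F||\nabla G|$. We write $\|\rho\|_{H^1(\mu_t)}=\|\rho\|_{L^2(\mu_t)}+\|\nabla\rho\|_{L^2(\mu_t)}$. If $\rho$ lies in the $\ell$-th chaos of $\mu_t$, then

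$$
\|\nabla^j\rho\|_{L^2(\mu_t)}^2\le(\ell/t)^j\|\rho\|^2_{L^2(\mu_t)},\quad\text{with equality for }j=1. \tag{2.1}
$$

A function is *regular* if it depends on finitely many coordinates and is smooth and bounded with all its derivatives.

Let $B=(B_n)$ be independent complex Brownian motions with $\mathbb E|B_n(t)|^2=t$. For a parameter $z\in\mathbb C^{\mathbb Z}$, put $Z(r)=z+B(r)$, $Z_n^+=Z_n$, and $Z_n^-=\bar Z_n$. Wick products

$$
:Z_{n_1}^{\iota_1}(r_1)\cdots Z_{n_d}^{\iota_d}(r_d):
$$

are formed with the covariance of $B$. They are random polynomials in $z$, and $\nabla$ and $\{\cdot,\cdot\}$ act on $z$. A superposition of such products is *$r$-forward* if all the times $r_i$ are at least $r$.

**Lemma 2.1.** *Let $F,G$ be Wick products, one with all times equal to $r$ and the other $r$-forward. Then*

$$
\{F,G\}=\sum_\pi i\,(p_\pi-q_\pi)\,r^{|\pi|-1}:F_{\setminus\pi}\,G_{\setminus\pi}:. \tag{2.2}
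$$

*The sum is over nonempty matchings $\pi$ of factors of $F$ with factors of $G$ of equal frequency and opposite sign. The numbers $p_\pi$ and $q_\pi$ count the matched factors of $F$ with sign $+$ and $-$, and $F_{\setminus\pi},G_{\setminus\pi}$ consist of the unmatched factors.*

*Proof.* A derivative removes one factor from a Wick product. Wick's theorem expands the resulting product over matchings, and each pair contributes the covariance $r$. A given $\pi$ arises once for each choice of the pair that was differentiated. This gives $p_\pi$ terms with coefficient $i$ and $q_\pi$ terms with coefficient $-i$. ∎

We use the convention $\int f\,dZ=f(0)z+\int_0^Tf\,dB$, so that $Z(r)=\int\mathbf 1_{\tau\le r}\,dZ(\tau)$. For a kernel $g$, write

$$
\mathcal I(g)=\sum_{\mathbf n\in\mathbb Z^d}\int_{[0,T]^d}g(\mathbf n,\boldsymbol\tau):dZ^{\iota_1}_{n_1}(\tau_1)\cdots dZ^{\iota_d}_{n_d}(\tau_d):.
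$$

A derivative in $z$ fixes one $n_i$ and sets $\tau_i=0$. By the Itô isometry and hypercontractivity, at $z=0$ we have

$$
\|\nabla^j\mathcal I(g)\|_{L^q(\mathbb P)}\lesssim\sup_{\boldsymbol\tau}\|g(\cdot,\boldsymbol\tau)\|_{\ell^2},\qquad j\geq0,\ q<\infty. \tag{2.3}
$$

## 3. On the truncated dynamics

Let $\Gamma=\{\mathbf n\in\mathbb Z^4:n_1-n_2+n_3-n_4=0\}$. On $\Gamma$ we write

$$
k=n_1-n_4,\qquad l=n_3-n_4,\qquad \Omega=n_1^2-n_2^2+n_3^2-n_4^2=-2kl.
$$

A *coefficient at scale $N$* is a function $c:\Gamma\to[-1,1]$ supported in $[-2N,2N]^4$ that vanishes when exactly one of $k,l$ is zero. We also require invariance under $n_1\leftrightarrow n_3$, under $n_2\leftrightarrow n_4$, and under $(n_1,n_3)\leftrightarrow(n_2,n_4)$. For two such coefficients, set

$$
\Sigma_n(c,c')=\sum_{\mathbf n\in\Gamma,\ n_4=n,\ kl\ne0}\frac{c(\mathbf n)c'(\mathbf n)}{\Omega(\mathbf n)}=O(\log^2N).
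$$

Given $c$ and real numbers $\gamma_n=O(\log^2N)$, $|n|\le2N$, consider

$$
H_t(x)=\frac12\sum_\Gamma c\,e^{it\Omega}x_{n_1}\bar x_{n_2}x_{n_3}\bar x_{n_4}+t^2\sum_n\gamma_n|x_n|^2,
$$

$$
dX_n=i\bar\partial_nH_t(X)\,dt+dB_n,\qquad X_0=0. \tag{3.1}
$$

Let $c^\circ$ equal $1$ if $kl\neq0$, equal $-1$ if $k=l=0$, and vanish otherwise. For a cutoff $m$, put

$$
c_m=c^\circ\prod_{i=1}^4m(n_i),\qquad b^m_n(t,x)=\sum_{n_4=n}c_m\,e^{it\Omega}x_{n_1}\bar x_{n_2}x_{n_3}.
$$

Then $b^m(t,x)=S(-t)\mathcal N_m(S(t)x)$. If $u^m$ solves (1.2) with $u_0=0$, then $X^m_t=S(-t)u^m(t)$ solves (3.1) with $c=c_m$, $\gamma=0$, and $dB_n=-ie^{-itn^2}d\beta_n$.

For $0<s\le t$, define

$$
Q_{s,t}\rho(x)=\mathbb E[\rho(X_s)\mid X_t=x],\qquad \mathcal M_t=\sum_n\Big(\partial_n\bar\partial_n-\frac{x_n\partial_n+\bar x_n\bar\partial_n}{t}\Big)-\{\,\cdot\,,H_t\}.
$$

**Lemma 3.1.** *The solution of (3.1) is global, and $X_t$ has law $\mu_t$. The maps $Q_{s,t}:L^q(\mu_s)\to L^q(\mu_t)$ are contractions, and $Q_{s,t}=Q_{r,t}Q_{s,r}$ for $s\le r\le t$. If $\rho$ is regular, then $\rho_r=Q_{s,r}\rho$ is bounded, has derivatives of polynomial growth, solves $\partial_r\rho_r=\mathcal M_r\rho_r$, and satisfies*

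$$
\|\rho_t\|^2_{L^2(\mu_t)}+\int_s^t\|\nabla\rho_r\|^2_{L^2(\mu_r)}dr=\|\rho\|_{L^2(\mu_s)}^2. \tag{3.2}
$$

*If $Q'$ corresponds to another Hamiltonian $H'$ of the same form, then*

$$
Q'_{s,t}\rho-Q_{s,t}\rho=-\int_s^tQ'_{r,t}\{\rho_r,H_r'-H_r\}\,dr. \tag{3.3}
$$

*Proof.* Only finitely many coordinates are involved. The drift is divergence free and tangent to the spheres centered at the origin. Hence neither (3.1) nor the diffusion generated by $\mathcal M$ explodes, and the density of $\mu_t$ solves the Fokker–Planck equation of (3.1). Conjugating that equation by this density gives $\partial_t-\mathcal M_t$.

The coefficients are polynomial in $x$. Schauder estimates on cylinders of polynomially small radius show that bounded solutions with regular data have derivatives of polynomial growth. This applies to $\partial_r-\mathcal M_r$ and to the backward Kolmogorov equation. Pairing with solutions of the latter shows that $X_t\sim\mu_t$ and that

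$$
\varphi_t=Q_{s,t}\varphi_s+\int_s^tQ_{r,t}(\partial_r-\mathcal M_r)\varphi_r\,dr \tag{3.4}
$$

for every smooth $\varphi$ with derivatives of polynomial growth. This identifies $\rho_r$ and gives (3.3). For (3.2), apply (3.4) to $|\rho_r|^2$, note that $(\partial_r-\mathcal M_r)|\rho_r|^2=-|\nabla\rho_r|^2$, and integrate against $\mu_t$. The remaining claims follow from Jensen's inequality and the Markov property. ∎

From now on, $H_r$ and $\rho_r$ are regarded as functions of $z$ through $x=Z(r)$. Inside expectations, expressions at time $r$ are evaluated at

$$
z=Y_r:=X_r-B_r.
$$

An $r$-forward polynomial then depends only on $X_r$ and the increments of $B$ after time $r$. Since $X_r\sim\mu_r$ is independent of these increments, *its law, jointly with its derivatives and with $Z(r)$, is the same as at $z=0$*. In particular, (2.3) applies. Moreover, $Y$ solves the Hamiltonian ODE generated by $H_r$, so

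$$
\frac d{dr}F_r(Y_r)=\big(\partial_rF_r+\{F_r,H_r\}\big)(Y_r). \tag{3.5}
$$

**Lemma 3.2.** *Let $\rho$ be regular, $\rho_r=Q_{s,r}\rho$, and $f$ bounded. For $s\le r\le t$, let $F_r$ be an $r$-forward polynomial of bounded degree in finitely many variables. Assume that its coefficients are $C^1$ in $r$, with $C^1$ norms having all moments. Then*

$$
\frac d{dr}\,\mathbb E\big[r\{\rho_r,F_r\}f(X_t)\big]=\mathbb E\Big[r\big\{\rho_r,\ \partial_rF_r+\{F_r,H_r\}\big\}f(X_t)\Big].
$$

*Proof.* Let $V_F$ be the vector field with $\{\cdot,F\}=V_F\cdot\nabla$. Differentiating the equation for $\rho_r$, we find that $\zeta_r=r\nabla\rho_r$ satisfies

$$
(\partial_r-\mathcal M_r)\zeta_r=-(DV_H)^T\zeta_r.
$$

The factor $r$ absorbs the term produced by the linear drift in $\mathcal M_r$.

Put $\eta_r=V_{F_r}(Y_r)f(X_t)$. It is measurable with respect to $(X_{r'})_{r'\ge r}$. Write the increment of $\zeta_r(X_r)\cdot\eta_r$ between $r$ and $r'>r$ as

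$$
\big(\zeta_{r'}(X_{r'})-\zeta_r(X_r)\big)\cdot\eta_{r'}+\zeta_r(X_r)\cdot(\eta_{r'}-\eta_r).
$$

By the Markov property, (3.4) applies to the expectation of the first term. We obtain

$$
\frac d{dr}\mathbb E[\zeta_r\cdot\eta_r]=\mathbb E\Big[\zeta_r\cdot\big(V_{\partial_rF}+DV_F\,V_H-DV_H\,V_F\big)f(X_t)\Big].
$$

By Jacobi's identity, $DV_F\,V_H-DV_H\,V_F=V_{\{F,H\}}$. ∎

## 4. Nonlinear estimates

Let $m$ be a cutoff at scale $N$. We estimate time integrals of a source $G=G'+G''$ in two situations.

**Case (A): removing interactions across a window.** Let $6R\le N$, and fix $\theta\in[0,1]$. For integers $|y|\le R$, put $J_y=[y-2R,y+2R]$. Let $a$ be the restriction of $c_m$ to quadruples having frequencies both inside and outside $J_y$. Define $H=H^{y,\theta}$ by

$$
c=c_m-(1-\theta)a,\qquad \gamma_n=2\Sigma_n(c,c)-2\Sigma_n(c_m,c_m). \tag{4.1}
$$

Up to an additive constant, $\partial_\theta H_r=G'_r+G_r''$, where

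$$
G'_r=\frac12\sum_\Gamma a\,e^{ir\Omega}Z_{n_1}\bar Z_{n_2}Z_{n_3}\bar Z_{n_4}(r),\qquad G_r''=4r^2\sum_n\Sigma_n(a,c):|Z_n(r)|^2:.
$$

Set $\kappa=1$. For a family of tensors indexed by $y$, set

$$
\|g\|_*=\Big\|\sup_{|y|\le R}|g_y(n_1+y,\dots,n_d+y)|\Big\|_{\ell^2}.
$$

For a family of matrices, shift both indices in the same way, take the entrywise supremum of the moduli, and let $\|\cdot\|_*$ be the operator norm on $\ell^2$ of the result. These norms are submultiplicative.

**Case (B): changing the cutoff in the nonlinearity.** Let $c=c_m$ and $\gamma=0$. Let $m',m''$ be cutoffs at scales in $[K,N]$, and fix $|n|\le K/2$. Let $a$ be the restriction of $c_{m'}-c_{m''}$ to $n_4=n$, and put

$$
G_r'=(b_n^{m'}-b_n^{m''})(r,Z(r)),\qquad G''_r=2r^2\Sigma_n(a,c)Z_n(r).
$$

Set $\kappa=K^{-1/2}$, and let $\|\cdot\|_*$ be the ordinary $\ell^2$ or operator norm.

In both cases $a=0$ when $kl=0$, so $G'$ is already Wick ordered. Let $0\leq t-s\le1$, and let $w\in C^1([s,t])$ satisfy $\sup|w|+\int|w'|\le2$. For $s\le r\le t$, define

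$$
F_r^{(0)}=\int_r^twG'\,dr',\qquad F^{(1)}_r=\int_r^t\big(\{F^{(0)},H\}+wG''\big)dr',\qquad F_r^{(j+1)}=\int_r^t\{F^{(j)},H\}\,dr'\quad(j\ge1),
$$

where all integrands are taken at time $r'$. These polynomials are $r$-forward. For $J\ge1$, the sum $F=\sum_{j\le J}F^{(j)}$ satisfies

$$
\partial_rF+\{F,H\}=-wG+\mathcal R,\qquad F_t=0,\qquad \mathcal R:=\{F^{(J)},H\}. \tag{4.2}
$$

**Proposition 4.1.** *Each $F_r^{(j)}$ is a sum of $O_j(1)$ terms $\mathcal I(g)$ of orders $d\le2j+4$. The kernel $g$ is constant in each $\tau_i$ on $[0,r]$, and for every $\varepsilon>0$,*

$$
\sup_{\boldsymbol\tau}\|g(\cdot,\boldsymbol\tau)\|_*\lesssim N^\varepsilon\kappa\,(t-r)^{j/2}. \tag{4.3}
$$

*In case (A), we have $\sum_i\iota_i=0$, and $g$ is supported on $\sum_i\iota_in_i=0$.*

By (2.3), Hölder's inequality, and the crude bound $\|\nabla H\|_{L^q}+\|\nabla^2H\|_{L^q}\lesssim N^{5/2}$, it follows that

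$$
\begin{aligned}
\|F_r^{(j)}\|_{L^q}+\|\nabla F_r^{(j)}\|_{L^q}&\lesssim N^\varepsilon\kappa\,(t-s)^{j/2},\\
\|\mathcal R_r\|_{L^q}+\|\nabla\mathcal R_r\|_{L^q}&\lesssim N^3(t-s)^{J/2}.
\end{aligned} \tag{4.4}
$$

The proof uses the divisor bound and the elementary estimate

$$
\Big|\int_I\psi(r)e^{ir\omega}dr\Big|\lesssim\min(|I|,|\omega|^{-1}), \tag{4.5}
$$

valid when $\psi$ has bounded supremum and variation.

*Proof of Proposition 4.1.* **Step 1: reduction to iterated integrals.** Up to a constant, $H_r$ is the sum of its Wick ordered quartic part and

$$
\sum_n\big(r^2\gamma_n+2r\,c(n,n,n,n)\big):|Z_n(r)|^2:.
$$

By Lemma 2.1, matchings with $p_\pi=q_\pi$ do not contribute. The bracket with $H_r$ therefore acts on coefficient tensors through finitely many operators $A(r)$ of four types:

- $1\to3$: one factor is replaced by three;
- $2\to2$: two factors *of equal sign* are replaced by two;
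- $3\to1$: three factors are replaced by one;
- $1\to1$: multiplication by $O(\log^2N)$.

The other factors are unchanged. In the first three types, the matrix entry is a constant multiple of $r^{|\pi|-1}c(\mathbf n')e^{ir\Omega(\mathbf n')}$, where $\mathbf n'\in\Gamma$ consists of the removed and created frequencies. Every operator preserves $\sum\iota_i$ and $\sum\iota_in_i$.

Let $v(r)$ be the coefficient tensor of $G'_r$. The part of $F^{(j)}_r$ generated by $G'$ is a sum of terms

$$
\int_{r<r_j<\dots<r_0<t}\ \sum_{\mathbf n}\big(A_j(r_j)\cdots A_1(r_1)\,w(r_0)v(r_0)\big)(\mathbf n):\prod_iZ^{\iota_i}_{n_i}(r_{e(i)}):\,dr_0\cdots dr_j,
$$

where $e(i)$ is the step at which the $i$-th factor was created.

We claim that $G''_r$ has coefficient tensor

$$
\sum_{A\text{ of type }3\to1}A(r)\,\frac{v(r)}{i\Omega}. \tag{4.6}
$$

For these matchings, $\mathbf n'$ is the quadruple of $v$ with the two signs exchanged, so the phases cancel.

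In case (B) there are four matchings, each of weight $\frac i2r^2$. They give $2r^2\Sigma_n(a,c)Z_n$.

In case (A) there are eight matchings with $(p_\pi,q_\pi)=(2,1)$, of weight $\frac i4r^2$, and eight with $(p_\pi,q_\pi)=(1,2)$, of weight $-\frac i4r^2$. In the second group the unmatched frequency is $n_1$ or $n_3$, and exchanging $(n_1,n_3)$ with $(n_2,n_4)$ reverses the sign of $\Omega$. Each group thus gives $2r^2\sum_n\Sigma_n(a,c):|Z_n|^2:$. This proves the claim.

We pair each term whose $A_1$ is of type $3\to1$ with the corresponding term generated by (4.6). Next we write $Z(r_e)=\int\mathbf 1_{\tau\le r_e}dZ(\tau)$ and freeze $\boldsymbol\tau$. This inserts, at each step $e$, the indicator of a half-line in $r_e$. For $e\geq1$ we absorb it in $A_e$. For $e=0$ we combine it with $w$ into a function $\chi$ of bounded variation. These indicators do not depend on $y$.

The kernel $g(\cdot,\boldsymbol\tau)$ is then $U^j_{[r,t]}$, where

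$$
\begin{aligned}
U_I^j={}&\int_{r_j<\dots<r_0\text{ in }I}A_j(r_j)\cdots A_1(r_1)\,\chi(r_0)v(r_0)\\
&+\int_{r_j<\dots<r_1\text{ in }I}A_j(r_j)\cdots A_1(r_1)\,\chi(r_1)\frac{v(r_1)}{i\Omega},
\end{aligned}
$$

and the second line is present only if $j\ge1$ and $A_1$ is of type $3\to1$. It remains to prove

$$
\|U_I^j\|_*\lesssim N^\varepsilon\kappa|I|^{j/2}\qquad\text{for all intervals }I\subset[s,t]. \tag{4.7}
$$

**Step 2: single integrals.** For each elementary operator,

$$
\Big\|\int_IA(r)\,dr\Big\|_*\lesssim N^\varepsilon|I|^{1/2}. \tag{4.8}
$$

Indeed, apply (4.5) to the entries. The resulting majorants are invariant under a common shift of the frequencies. For types $1\to3$ and $3\to1$, the squared norm is at most a constant times

$$
|I|^2+\sum_{0<|k|,|l|\le4N}\min(|I|,|kl|^{-1})^2\lesssim|I|\log^2N.
$$

For type $2\to2$, use Schur's test and the bound

$$
\sum_{k\in\mathbb Z}\min\big(|I|,|k(k+k_0)|^{-1}\big)\lesssim|I|^{1/2},\quad\text{uniformly in }k_0. \tag{4.9}
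$$

Type $1\to1$ is immediate.

In case (A), shift by $y$ and let $\lambda(n)\geq1$ be the distance from $n$ to whichever of $\mathbb Z\cap J_0$ and $\mathbb Z\setminus J_0$ does not contain it. In case (B), let $\lambda=K/2$. On the support of $a$ we have $|k|+|l|\ge\lambda(n_4)$. Summing over the possible values of $n_4$ gives $\sum1/\lambda(n_4)\lesssim\kappa^2\log N$. Since $\sum(kl)^{-2}\lesssim1/\lambda$ over $kl\neq0$, $|k|+|l|\ge\lambda$, we obtain

$$
\|a/\Omega\|_*\lesssim N^\varepsilon\kappa. \tag{4.10}
$$

Together with (4.5), this proves (4.7) for $j=0$.

**Step 3: the case $j=1$.** Let $I=[t_1,t_2]$. Integration by parts gives, for almost every $r_1$,

$$
\int_{r_1}^{t_2}\chi v\,dr_0=-\chi(r_1)\frac{v(r_1)}{i\Omega}+\int_{(r_1,t_2]}\frac{v(r_0)}{i\Omega}\,\varpi(dr_0),
$$

where $\varpi=\chi(t_2)\delta_{t_2}-d\chi$ has bounded mass. By Fubini's theorem, (4.8), and (4.10), the last term contributes $O(N^\varepsilon\kappa|I|^{1/2})$ to $U_I^1$. The first term contributes

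$$
-\int_IA_1(r)\chi(r)\frac{v(r)}{i\Omega}\,dr. \tag{4.11}
$$

For type $3\to1$, this is cancelled exactly by the second line of $U_I^1$. For type $1\to1$, it is bounded using (4.10).

For type $1\to3$, the entries of (4.11) are indexed by the quadruple $\mathbf n$ of $v$ and the parameters $(k',l')$ of $\mathbf n'$. They are bounded by a constant times

$$
\frac{|a|}{|\Omega|}\min\big(|I|,|\Omega-2k'l'|^{-1}\big).
$$

Each value of $k'l'$ is attained $O(N^\varepsilon)$ times on the support of $c$. The square sum of the minimum over $(k',l')$ is therefore $O(N^\varepsilon|I|)$, and (4.10) gives the desired bound.

For type $2\to2$, we may assume by symmetry that $(n_1,n_3)$ is replaced by $(n_1',n_3')$. In case (B) this is the only possibility. The total phase is $\Omega(n_1',n_2,n_3',n_4)$, which does not depend on the summation variable $n_1$. The entries are thus bounded by a constant times

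$$
\min\big(|I|,|\Omega(n_1',n_2,n_3',n_4)|^{-1}\big)\sum_{n_1}\frac{|a|}{|\Omega|}.
$$

By (4.9), the square sum of the first factor over $n_1'$ is $O(|I|)$. Since $k+l=n_2-n_4$ and $|k|+|l|\ge\lambda(n_4)$, the second factor is

$$
O\Big(\frac{\log N}{\lambda(n_4)+|n_2-n_4|}\Big).
$$

Its square sum over $n_2,n_4$ is $O(\kappa^2\log^3N)$. This proves (4.7) for $j=1$.

**Step 4: higher orders.** Let $\mathbb A_I^{i,j}$ be the time-ordered integral of $A_j\cdots A_{i+1}$ over $I$. Split $I$ into its left and right halves $I^-$ and $I^+$. Then

$$
U_I^j=U^j_{I^-}+U^j_{I^+}+\sum_{i=0}^{j-1}\mathbb A^{i,j}_{I^-}U^i_{I^+},\qquad
\mathbb A^{i,j}_I=\mathbb A^{i,j}_{I^-}+\mathbb A^{i,j}_{I^+}+\sum_{i<i'<j}\mathbb A^{i',j}_{I^-}\mathbb A^{i,i'}_{I^+}.
$$

The second line in the definition of $U^j$ obeys the first identity with $i\geq1$, so it is included.

Let $j\geq2$. Assume (4.7) at lower orders, and assume

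$$
\|\mathbb A^{i,j}_I\|_*\lesssim N^\varepsilon|I|^{(j-i)/2}. \tag{4.12}
$$

Then the sum over $i$ is $O(N^{2\varepsilon}\kappa|I|^{j/2})$. Bisect $L$ times, and use the trivial bound $\|U^j_{I'}\|_*\lesssim N^{C_j}|I'|^j$ on the smallest intervals. This gives

$$
\|U_I^j\|_*\lesssim N^{2\varepsilon}\kappa\sum_{\ell<L}2^\ell(2^{-\ell}|I|)^{j/2}+2^LN^{C_j}(2^{-L}|I|)^j.
$$

Take $2^L\sim N^{C_j+1}$. Since $j\ge2$ and $\kappa\ge N^{-1/2}$, we obtain (4.7) with only a further logarithmic loss. The same induction, applied to the second identity and started from (4.8), proves (4.12). As $\varepsilon$ is arbitrary, the proof is complete. ∎

We draw one consequence in each case.

**Lemma 4.2.** *In case (B), for all $0\le s\le t\le T$ and $q<\infty$,*

$$
\Big\|\int_s^t(b_n^{m'}-b_n^{m''})(r,X_r^m)\,dr\Big\|_{L^q}\lesssim N^\varepsilon\langle n\rangle K^{-1/2}.
$$

*Proof.* Split $[s,t]$ into $O(N^\varepsilon)$ intervals of length at most $N^{-\varepsilon}$. On such an interval $[t_1,t_2]$, take $w=1$ and $J\ge8/\varepsilon$. By (3.5) and (4.2),

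$$
\int_{t_1}^{t_2}G_r(Y_r)\,dr=F_{t_1}(Y_{t_1})+\int_{t_1}^{t_2}\mathcal R_r(Y_r)\,dr.
$$

By (4.4), this is $O(N^\varepsilon K^{-1/2})$ in $L^q$. The term $G''$ is harmless, because $\Sigma_n(a,c)=O(\langle n\rangle K^{-1}\log K)$ by Lemma A.1. ∎

**Lemma 4.3.** *In case (A), let $s>0$, and let $\rho$ be a polynomial in the $\ell$-th chaos of $\mu_s$ that does not depend on $y$. Then*

$$
\sum_{|y|\le R}\big\|\{\rho,F_s^{(j)}\}\big\|_{L^2}^2\lesssim N^\varepsilon s^{-1}(\ell+1)^{2j+4}\|\rho\|_{L^2(\mu_s)}^2.
$$

*Proof.* Consider one term $\mathcal I(g_y)$, of order $d$. In (2.2), group the matchings according to the set $E\subset\{1,\dots,d\}$ of matched factors of $\mathcal I(g_y)$. Put $\iota(E)=\sum_{i\in E}\iota_i$. The contribution of $E$ is

$$
T_{E,y}=-i\,\iota(E)\,s^{|E|-1}\sum_{\mathbf n_E}\partial_{\mathbf n_E}\rho\diamond\mathcal I\big(g_y(\mathbf n_E,\cdot)\big).
$$

Here $\diamond$ is the Wick product, $\partial_{\mathbf n_E}$ differentiates in the variables conjugate to the factors in $E$, and $\boldsymbol\tau_E=0$. *Only sets with $\iota(E)\neq0$ contribute.*

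Wick multiplication symmetrizes the tensor product of the kernels. Hence

$$
\|T_{E,y}\|_{L^2}^2\lesssim s^{2|E|-2}(\ell+1)^{d-|E|}\int\sum_{\mathbf n_{E^c}}\Big\|\sum_{\mathbf n_E}g_y(\mathbf n,\boldsymbol\tau)\,\partial_{\mathbf n_E}\rho\Big\|_{L^2}^2d\boldsymbol\tau_{E^c}.
$$

On the support of $g_y$, the momentum $P(\mathbf n_E)=\sum_{i\in E}\iota_in_i$ is determined by $\mathbf n_{E^c}$. By the Cauchy–Schwarz inequality, the integrand is at most

$$
\sum_{P_0\in\mathbb Z}\Big(\sum_{\mathbf n_E:\,P=P_0}\|\partial_{\mathbf n_E}\rho\|_{L^2}^2\Big)\Big(\sum_{\mathbf n:\,P=P_0}|g_y(\mathbf n,\boldsymbol\tau)|^2\Big).
$$

Let $\bar g$ be the shifted supremum that defines $\|g\|_*$. Shifting all frequencies by $y$ changes $P$ by $\iota(E)y$. Since $\iota(E)\ne0$, different values of $y$ give disjoint sets of indices, and so

$$
\sum_y\sum_{P=P_0}|g_y|^2\le\sum_y\ \sum_{P=P_0-\iota(E)y}\bar g^{\,2}\le\|g\|_*^2.
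$$

The lemma now follows from (2.1) and (4.3). ∎

## 5. Proof of Theorem 1.1

Write $Q^m$ for the operators associated with $X^m$. The main point is the following comparison.

**Proposition 5.1.** *Let $\delta=1/600$. Let $m,m'$ be cutoffs at scales $N\le N'$, and let $0<s\le t\le T$. If $\rho$ depends only on the modes $|n|\le N^{1/3}$, then*

$$
\|Q^m_{s,t}\rho-Q^{m'}_{s,t}\rho\|_{L^1(\mu_t)}\lesssim N^{-\delta}\|\rho\|_{H^1(\mu_s)}.
$$

We first treat one time step. Let $R$ be large and put $h=R^{-1/100}$. Let $m$ be a cutoff at a scale $N\in[6R,R^6]$, so that $N\le h^{-600}$. Let $Q^{y,\theta}$ correspond to (4.1), so that $Q^{y,1}=Q^m$. We denote by $\operatorname{Av}_y$ the average over $|y|\le R$.

**Lemma 5.2.** *Let $h\le s\le t\le s+2h$. Let $\rho$ be a bounded function of finitely many modes, independent of $y$, with $\|\rho\|_{L^2(\mu_s)}\le1$ and $\|\nabla\rho\|_{L^2(\mu_s)}\le h^{-1/2}$. Then*

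$$
\operatorname{Av}_y\|Q^m_{s,t}\rho-Q^{y,0}_{s,t}\rho\|_{L^1(\mu_t)}\lesssim h^2.
$$

*Proof.* Put $D=h^{-5}$. Let $\rho^\flat=\sum_\ell e^{-\ell/D}\rho^{[\ell]}$, where $\rho^{[\ell]}$ are the chaos components of $\rho$. By Mehler's formula, $\rho^\flat$ is regular. By (2.1),

$$
\|\rho-\rho^\flat\|_{L^2}\le(s/D)^{1/2}\|\nabla\rho\|_{L^2}\lesssim h^2.
$$

It therefore suffices to treat $\rho^\flat$.

Let $\rho_r=Q^{y,\theta}_{s,r}\rho^\flat$ and $|f|\le1$. By (3.3), with $X$ the solution for $H^{y,\theta}$,

$$
\partial_\theta\int f\,Q^{y,\theta}_{s,t}\rho^\flat\,d\mu_t=-\int_s^t\mathbb E\big[\{\rho_r,G_r\}f(X_t)\big]dr.
$$

Use case (A) with $w(r)=s/r$. By Lemma 3.2 and (4.2), the right-hand side equals

$$
-\mathbb E\big[\{\rho^\flat,F_s\}f(X_t)\big]-\int_s^t\frac rs\,\mathbb E\big[\{\rho_r,\mathcal R_r\}f(X_t)\big]dr.
$$

Since $r/s\le3$, taking the supremum over $f$ gives

$$
\|Q^m_{s,t}\rho^\flat-Q^{y,0}_{s,t}\rho^\flat\|_{L^1}\le\int_0^1\Big(\sum_{j\le J}\|\{\rho^\flat,F_s^{(j)}\}\|_{L^1}+3\int_s^t\|\nabla\rho_r\|_{L^2}\|\nabla\mathcal R_r\|_{L^2}dr\Big)d\theta.
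$$

By (3.2) and (4.4), the last term is $O(N^3h^{J/2})$. This is $O(h^2)$ for a large absolute constant $J$.

Choose $\varepsilon$ so that $N^\varepsilon\le h^{-1/2}$. For $6\le j\le J$, estimate (4.4) gives

$$
\|\{\rho^\flat,F_s^{(j)}\}\|_{L^1}\le\|\nabla\rho^\flat\|_{L^2}\|\nabla F_s^{(j)}\|_{L^2}\lesssim h^{-1/2}N^\varepsilon h^3\le h^2.
$$

For $j\le5$, Lemma 4.3 gives

$$
\operatorname{Av}_y\|\{\rho^\flat,F_s^{(j)}\}\|_{L^2}\lesssim R^{-1/2}N^\varepsilon s^{-1/2}\sum_\ell e^{-\ell/D}(\ell+1)^7\lesssim h^{50}h^{-1}D^8=h^9.
$$

This proves the lemma. ∎

*Proof of Proposition 5.1.* We may assume that $N$ is large, that $\rho$ is regular, and that $\|\rho\|_{H^1(\mu_s)}\le1$. We may also assume $N'\le N^2$, since the general case follows by summing over the scales $N^{2^i}$. Put $R=\lceil N^{1/3}\rceil$. Then $N,N'\in[6R,R^6]$ and $h^{1/2}\le N^{-\delta}$.

If $s<h$, then (2.1) shows that $\rho$ is within $h^{1/2}$ of a constant in $L^2(\mu_s)$. Both operators fix constants, so the claim follows.

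Let $s\ge h$ and $\rho_r=Q^m_{s,r}\rho$. By (3.2), every subinterval of $[s,t]$ of length $h$ contains a time at which $\|\nabla\rho_r\|_{L^2}\le h^{-1/2}$. We can thus choose

$$
s=s_0<\dots<s_L=t,\qquad s_{i+1}-s_i\le2h,\qquad L\lesssim h^{-1},
$$

so that this bound holds at $s_0,\dots,s_{L-1}$. The times $s_i$ and the functions $\rho_{s_i}$ do not depend on $y$. We have

$$
Q^m_{s,t}\rho-Q^{y,0}_{s,t}\rho=\sum_{i<L}Q^{y,0}_{s_{i+1},t}\big(Q^m_{s_i,s_{i+1}}-Q^{y,0}_{s_i,s_{i+1}}\big)\rho_{s_i}.
$$

By Lemma 5.2 and contractivity in $L^1$,

$$
\operatorname{Av}_y\|Q^m_{s,t}\rho-Q^{y,0}_{s,t}\rho\|_{L^1}\lesssim h. \tag{5.1}
$$

The same holds for $m'$ and its decoupled operators $\widetilde Q^{y,0}$.

At $\theta=0$, the modes in $J_y$ form a closed system, independent of the other modes. The function $\rho$ depends only on these modes, because $J_y\supset[-R,R]$. The closed systems obtained from $m$ and $m'$ have the same quartic part. By (4.1) and Lemma A.1, their diagonal coefficients satisfy

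$$
\|\gamma-\widetilde\gamma\|_{\ell^2(J_y)}\lesssim R^{3/2}N^{-1}\log N\lesssim R^{-1}.
$$

Applying (3.3) and (3.2) to the closed systems gives

$$
\|Q^{y,0}_{s,t}\rho-\widetilde Q^{y,0}_{s,t}\rho\|_{L^1}\lesssim R^{-1}.
$$

Combining this with (5.1) for $m$ and $m'$ proves the proposition. ∎

Interpolate Proposition 5.1 with contractivity in $L^4$. For polynomials $\varphi,\psi$, with $\varphi$ depending only on the modes $|n|\le N^{1/3}$, we get

$$
\begin{aligned}
&\big|\mathbb E[\varphi(X_s^m)\psi(X_t^m)]-\mathbb E[\varphi(X^{m'}_s)\psi(X_t^{m'})]\big|\\
&\qquad\lesssim N^{-\delta/3}\big(\|\varphi\|_{H^1(\mu_s)}+\|\varphi\|_{L^4(\mu_s)}\big)\|\psi\|_{L^2(\mu_t)}.
\end{aligned} \tag{5.2}
$$

For $s=0$, the left-hand side vanishes. This estimate removes the loss $N^\varepsilon$ from Lemma 4.2.

**Lemma 5.3.** *Let $m$ be a cutoff at scale $N$, and let $0\le s\le t\le T$.*

(i) *If $m'$ is a cutoff at scale $K\le N$ and $|n|\le K/2$, then*

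$$
\Big\|\int_s^t(b_n^m-b_n^{m'})(r,X_r^m)\,dr\Big\|_{L^2}\lesssim\langle n\rangle K^{-1/3}.
$$

(ii) *For all $n$ and all $q<\infty$,*

$$
\|X_n^m(t)-X_n^m(s)\|_{L^q}\lesssim\langle n\rangle(t-s)^{1/10}.
$$

*Proof.* (i) By a dyadic telescoping sum, it suffices to treat $b_n^{m''}-b_n^{m'}$, where $m''$ has scale between $K$ and $\min(2K,N)$. Fix a large integer $M$.

If $N\le K^M$, apply Lemma 4.2 with $\varepsilon=1/(6M)$. If $N>K^M$, write the second moment as a double time integral of two-time correlations. The polynomials involved depend on the modes of size at most $4K$, and their norms in (5.2) are $O(K^2)$. We may therefore replace $X^m$ by the solution for a cutoff at scale $K^M$, at the cost of

$$
O(K^{4-M\delta/3})=O(K^{-1}).
$$

This reduces the claim to the previous case.

(ii) We may assume that $q$ is even and $0<t-s<1$. Put $K=\lceil(t-s)^{-1/4}\rceil$. If $|n|>K/2$, the claim follows from $X_r\sim\mu_r$.

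Otherwise, fix $M=M(q)$ large, and suppose first that $N\le K^M$. Let $m'$ be a cutoff at scale $K$, or $m'=m$ if $N\le K$. The increment equals

$$
B_n(t)-B_n(s)+i\int_s^tb_n^{m'}dr+i\int_s^t(b_n^m-b_n^{m'})\,dr.
$$

By Lemma 4.2, its $L^q$ norm is at most a constant times

$$
(t-s)^{1/2}+(t-s)K^2+\langle n\rangle K^{-2/5}\lesssim\langle n\rangle(t-s)^{1/10}.
$$

If $N>K^M$, expand the $q$-th moment into two-time correlations of monomials. By (5.2), passing to scale $K^M$ changes it by $O(K^{-M\delta/3})=O((t-s)^q)$. ∎

*Proof of Theorem 1.1.* We first take $u_0=0$.

**Tightness.** Interpolating Lemma 5.3(ii) with $\|X^m_n(t)\|_{L^q}\lesssim1$ bounds the increments by $(\langle n\rangle|t-s|^{1/10})^\eta$ for every $\eta\in(0,1]$. Kolmogorov's criterion gives

$$
\mathbb E\|X_n^m\|^p_{C^{\eta/20}([0,T])}\lesssim\langle n\rangle^{\eta p}.
$$

Choose $\eta$ with $(\sigma+2\eta)p<-1$. Then $X^m$ is bounded in probability in $C^{\eta/20}([0,T];\mathcal FL^{\sigma+\eta,p})$. It is therefore tight in $C([0,T];\mathcal FL^{\sigma,p})$.

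**Convergence and the Markov property.** By Proposition 5.1, density, and contractivity, $Q^{m_N}_{s,t}$ converges strongly as an operator $L^1(\mu_s)\to L^1(\mu_t)$. The limit $Q_{s,t}$ does not depend on the cutoffs. For $0<t_1<\dots<t_L$ and bounded $f_i$, the Markov property of $X^{m_N}$ yields

$$
\mathbb E\prod_{i=1}^Lf_i(X^{m_N}_{t_i})\longrightarrow\int f_L\,Q_{t_{L-1},t_L}\big(f_{L-1}\cdots Q_{t_1,t_2}f_1\big)\,d\mu_{t_L}.
$$

Hence $X^{m_N}$ converges in law to a process $X$ that does not depend on the cutoffs, and $X_t\sim\mu_t$. The formula also shows that the conditional law of the past, given the present and the future, depends only on the present. Thus $X$ is Markov.

**The equation.** Let $(X,B)$ be a subsequential limit in law of $(X^{m_N},B)$. Independence of the increments of $B$ from the past of $(X,B)$ passes to the limit. Let $m'$ be any cutoff at scale $K\geq2|n|$. By (3.1), Lemma 5.3(i), and Fatou's lemma,

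$$
\Big\|X_n(t)-B_n(t)-i\int_0^tb_n^{m'}(r,X_r)\,dr\Big\|_{L^2}\lesssim\langle n\rangle K^{-1/3}.
$$

This is the mild equation for $u(t)=S(t)X_t$. It also expresses $B$ as a function of $X$, the same for every subsequence. The whole sequence of pairs therefore converges. Each $\beta_n$ is a continuous function of $B_n$ by integration by parts, and the law of $W$ is fixed. Since $T$ is arbitrary, the theorem follows for $\alpha=0$.

**General data.** Let $\alpha>0$, and let $u^m$ be the solution with zero data. Then $u^m(\alpha+\cdot)$ solves (1.2) with initial law $\mu_\alpha$ and noise $W(\alpha+\cdot)-W(\alpha)$. This proves the theorem for $\nu=\mu_\alpha$.

For $\nu=g\,\mu_\alpha$, weight these laws by the value of $g$ at the initial datum. Approximate $g$ in $L^1(\mu_\alpha)$ by bounded continuous functions. The error is uniform in $m$, so convergence in law persists. Weighting by a function of the initial datum preserves the Markov property, the Wiener property of the noise, and convergence in probability. This completes the proof. ∎

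## Appendix A. On the resonant sum

The sum $\Sigma_n$ is not absolutely convergent in the limit of large scales. The next lemma shows that all cutoffs give it the same limit. This is why (1.2) needs no renormalization beyond Wick ordering.

**Lemma A.1.** *Let $m,m'$ be cutoffs at scales at least $K$, and let $|n|\le K/2$. Then*

$$
\Sigma_n(c_m,c_{m'})=\frac{\pi^2}6+O\big(\langle n\rangle K^{-1}\log K\big).
$$

*Proof.* The product $\omega=mm'$ is a cutoff at the smaller of the two scales, which we may take to be $K$. We have

$$
\Sigma_n=-\frac12\sum_{kl\neq0}\frac{\omega(n+k)\,\omega(n+l)\,\omega(n+k+l)}{kl}.
$$

Let $n=0$ and put $j=-k-l$. The numerator is symmetric in $(k,l,j)$. For $j\ne0$ we have

$$
\frac1{kl}+\frac1{lj}+\frac1{jk}=0,
$$

so these terms cancel. The terms with $j=0$ give

$$
\frac12\sum_{k\ne0}\frac{\omega(k)^2}{k^2}=\frac{\pi^2}6+O(K^{-1}).
$$

For general $n$, put $\Delta(j)=|\omega(n+j)-\omega(j)|$. It vanishes for $|j|<K/2$, and $\sum_j\Delta(j)\le2|n|$ by monotonicity. Therefore

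$$
|\Sigma_n-\Sigma_0|\le\sum_{0<|k|,|l|\le3K}\frac{\Delta(k)+\Delta(l)+\Delta(k+l)}{|kl|}\lesssim|n|\frac{\log K}K.
$$

For the last summand we used that $\max(|k|,|l|)\ge K/4$ whenever $|k+l|\ge K/2$. ∎

## References

1. J. Bourgain, *Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations, I*, Geom. Funct. Anal. 3 (1993).
2. K. Cheung, R. Mosincat, *Stochastic nonlinear Schrödinger equations on tori*, arXiv:1803.02817.
3. J. Colliander, T. Oh, *Almost sure well-posedness of the cubic nonlinear Schrödinger equation below $L^2(\mathbb T)$*, Duke Math. J. 161 (2012).
4. A. Deya, *Cubic NLS on the circle with white-noise initial data: a strong solution*, arXiv:2612.12903.
5. Y. Deng, A. Nahmod, H. Yue, *Random tensors, propagation of randomness, and nonlinear dispersive equations*, Invent. Math. 228 (2022).
6. J. Forlano, T. Oh, Y. Wang, *Stochastic nonlinear Schrödinger equation with almost space-time white noise*, J. Aust. Math. Soc. 109 (2020); arXiv:1805.08413.
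7. A. Grünrock, S. Herr, *Low regularity local well-posedness of the derivative nonlinear Schrödinger equation with periodic initial data*, SIAM J. Math. Anal. 39 (2008).
8. M. Gubinelli, N. Perkowski, *The infinitesimal generator of the stochastic Burgers equation*, Probab. Theory Related Fields 178 (2020).
9. S. Janson, *Gaussian Hilbert Spaces*, Cambridge University Press, 1997.
10. C. Le Bris, P.-L. Lions, *Existence and uniqueness of solutions to Fokker–Planck type equations with irregular coefficients*, Comm. Partial Differential Equations 33 (2008).
11. T. Lyons, *Differential equations driven by rough signals*, Rev. Mat. Iberoamericana 14 (1998).
12. T. Oh, J. Quastel, P. Sosoe, *Global dynamics for the stochastic KdV equation with white noise as initial data*, arXiv:2308.04576.
13. T. Oh, N. Tzvetkov, Y. Wang, *Solving the 4NLS with white noise initial data*, arXiv:1902.06169.
14. T. Oh, Y. Wang, *Global well-posedness of the one-dimensional cubic nonlinear Schrödinger equation in almost critical spaces*, arXiv:1806.08761.
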